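\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\renewcommand{\labelenumi}{\bf\Roman{enumi}.}
\newcommand{\Ni}{{\bf N}}
\newcommand{\Zi}{{\bf Z}}
\newcommand{\Ri}{{\bf R}}
\newcommand{\Ci}{{\bf C}}
\newcommand{\cc}{{\cal C}}
\newcommand{\cl}{{\cal L}}
\newcommand{\dist}{\mathop{\rm dist}}

\begin{document}

\begin{center}
{\Large\bf Floquet theory fails for scalar parabolic\\[2mm]
equations with analytic coefficients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct real scalar parabolic equations on a square, with analytic
time-periodic coefficients, which have a solution with double exponential decay.
The exponent can be taken arbitrarily close to the optimal one.
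As a consequence, the Floquet solutions of such equations need not be complete.
\end{abstract}

\section{Introduction}

By Floquet's theorem, every solution of a linear system of ordinary differential
equations with periodic coefficients is a sum of solutions
$e^{\lambda t}\sum_k t^k p_k(t)$ with periodic $p_k$.
Whether solutions of this form are complete for a time-periodic parabolic equation
is an old problem, which comes from the stability theory of periodic
flows~\cite{Yud}.
Accounts of it are given by Kuchment in \cite{Kuc1} Chapter~5 and \cite{Kuc2} Section~9.
The basic obstruction to completeness is a non-zero solution of the adjoint equation
which decays faster than every exponential.

For scalar equations on an interval a Floquet theory was developed by
Chow--Lu--Mallet-Paret \cite{CLM}.
For abstract equations in a Hilbert space there are counterexamples,
see \cite{Kuc1} and \cite{EZK}.
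Kostianko--Zelik \cite{KZ} found a \emph{system} of reaction--diffusion--advection
equations with smooth periodic coefficients all of whose solutions decay like
$e^{-ct^3}$.
For scalar equations, Miller \cite{Mil} constructed a solution which vanishes in finite
time, but his leading coefficients are only H\"older continuous in time.
Recently Krymskii--Logunov--Pagano \cite{KLP} obtained double exponential decay for
the heat equation with a bounded continuous drift, and Kukavica--Xu \cite{KX} obtained
Gaussian decay with a bounded complex potential.
In the last two results the coefficients are not required to be periodic in time.

Here we show that completeness fails for a real scalar equation whose coefficients
are periodic and \emph{analytic in all variables}.

Like the examples above, ours passes the solution from one Fourier mode to
ever higher ones. This idea goes back to Pli\'s \cite{Pli}, Miller \cite{Mil} and
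Meshkov \cite{Mes}.
In the usual constructions each transfer is made by a perturbation which is switched
off once it has done its work.
An analytic periodic perturbation cannot be switched off.
It acts on all later modes and feeds lower frequencies, and any uncompensated
contribution to a low frequency eventually dominates the solution.
We shall see that these contributions vanish if countably many scalar
conditions hold.
To leading order each condition prescribes one Fourier coefficient of the potential at
one time. Conditions on the same coefficient occur at well separated times.
Therefore they can all be met by interpolation, with no loss in the radius of analyticity.

\smallskip

Let $n\geq2$ and $\Omega=(0,\pi)^n$.
Let $a_1,\ldots,a_n\colon\Ri\to(0,\infty)$ be real analytic and $2\pi$-periodic.
We consider the problem
\begin{equation}\label{eq}
\partial_tu=\sum_{i=1}^n a_i(t)\,\partial_i^2u+q(t,x)\,u,
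\qquad u(t)|_{\partial\Omega}=0,
\end{equation}
where $q$ is real, smooth on $\Ri\times\overline\Omega$ and $2\pi$-periodic in $t$.
The {\bf period map} is the operator $U\colon u(0)\mapsto u(2\pi)$ on $L_2(\Omega)$.
A {\bf Floquet solution} is a solution whose initial value is a generalized
eigenvector of $U$ for a non-zero eigenvalue.
The Floquet solutions are called {\bf complete} if their initial values span a
dense subspace of $L_2(\Omega)$. Set
\[
\gamma_0=\frac1{4\pi}\int_0^{2\pi}\Big|\frac{d}{dt}\log\frac{a_2(t)}{a_1(t)}\Big|\,dt .
\]
Our main result reads as follows.

\begin{thm}\label{main}
Let $n=2$ and suppose that $a_2/a_1$ is not constant. Let $\gamma\in(0,\gamma_0)$.
Then there exists a $D\in\Ni$ such that for all $\sigma,\varepsilon>0$ there are
a real potential $q$ and a real solution
$u\in C^\infty([0,\infty)\times\overline\Omega)$ of~\eqref{eq} with the following properties.
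\begin{enumerate}
\item The function $q$ is a trigonometric polynomial in $t$ of degree at most $D$.
Its coefficients are $2\pi$-periodic in $x_1$ and $x_2$ and holomorphic on the set
$\{x\in\Ci^2:|{\rm Im}\,x_1|,|{\rm Im}\,x_2|<\sigma\}$.
On this set $|q(t,x)|\leq\varepsilon$ for all $t\in\Ri$.
\item There are $c_1,c_2>0$ such that
\[
\exp(-c_1e^{\gamma t})\leq\|u(t)\|_2\leq\exp(-c_2e^{\gamma t})
\]
for all $t\geq0$.
\end{enumerate}
\end{thm}

By duality one obtains the failure of completeness.

\begin{cor}\label{cor}
Let $n\geq2$ and suppose that $a_2/a_1$ is not constant.
Then for all $\sigma,\varepsilon>0$ there exists a potential $q(t,x_1,x_2)$ as in
Theorem~{\rm\ref{main}.I} such that the closed span of the initial values of the
Floquet solutions of~\eqref{eq} has infinite codimension in $L_2(\Omega)$.
\end{cor}

For example one may take $a_1=1+\varepsilon\cos t$ and $a_2=\ldots=a_n=1$.
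So there are counterexamples which are arbitrarily close to the heat equation in an
analytic norm.
The solution $u$ is odd and $2\pi$-periodic in each space variable, and both
results hold on the torus with the same proofs.

The number $\gamma_0$ is optimal.
If $n=2$ then no non-zero solution decays faster than $\exp(-Ce^{\gamma_0t})$ for all $C$,
and if $a_2/a_1$ is constant then there is no double exponential decay at all
(Proposition~\ref{sharp}).
In particular, the time dependence of the principal part is essential for our method.
We make no claim about completeness for the equation $\partial_tu=\Delta u+qu$.

In Section~\ref{Schain} we introduce an approximate solution and a weight adapted to it.
Section~\ref{Scross} treats the equation for a single Fourier coefficient and
identifies the solvability conditions.
These conditions are solved in Section~\ref{Spot}, which ends with the proofs of
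Theorem~\ref{main} and Corollary~\ref{cor}.
The lower bounds are proved in Section~\ref{Sopt}.

\section{A chain of modes}\label{Schain}

In this and the next two sections we assume the hypotheses of Theorem~\ref{main}.
We write $\Ni=\{1,2,\ldots\}$ and $|\xi|=|\xi_1|+|\xi_2|$. For all $\xi\in\Ni^2$ set
\[
S_\xi(x)=\sin(\xi_1x_1)\sin(\xi_2x_2),
\qquad Q(t,\xi)=a_1(t)\xi_1^2+a_2(t)\xi_2^2 .
\]
The operator $\cl=\partial_t-a_1\partial_1^2-a_2\partial_2^2$ acts on the
coefficient of $S_\xi$ as $\partial_t+Q(t,\xi)$.

The construction depends on $\sigma\geq1$ and on an integer $N$.
The letters $c$ and $C$ denote positive constants which depend only on
$a_1$, $a_2$ and $\gamma$, and $A\asymp B$ means $cB\leq A\leq CB$.
\emph{We always assume that $N$ is sufficiently large in terms of
$a_1$, $a_2$, $\gamma$ and $\sigma$.}

The function $r=a_2/a_1$ is analytic, periodic and not constant.
Let $(\tau_j)_{j\in\Zi}$ be its points of local extremum in increasing order, numbered such that
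$\tau_0\in(-2\pi,0]$ is a local maximum.
There is an even $P$ such that $\tau_{j+P}=\tau_j+2\pi$ for all $j$.
If $j$ is even set $A_j=a_1$, $r_j=r$ and $(k,l)=(\xi_1,\xi_2)$.
If $j$ is odd set $A_j=a_2$, $r_j=1/r$ and $(k,l)=(\xi_2,\xi_1)$.
We call $(k,l)$ the {\bf $j$-coordinates} of $\xi$. Then
\[
Q(t,\xi)=A_j(t)\,(k^2+r_j(t)\,l^2).
\]
The function $r_j$ is strictly increasing on $[\tau_{j-1},\tau_j]$ and strictly decreasing
on $[\tau_j,\tau_{j+1}]$. Moreover, $\prod_{j=1}^Pr_j(\tau_j)=e^{2\pi\gamma_0}$.

Define $\theta_j>0$ by $\theta_j^2=r_j(\tau_j)\,e^{-2\pi(\gamma_0-\gamma)/P}$.
Fix $\rho>0$ such that, for all $j$, one has $\tau_{j+1}-\tau_j>10\rho$ and $r_j>\theta_j^2$ on
$[\tau_j-6\rho,\tau_j]$.
For all $j\geq0$ set
\[
t_j=\tau_j-4\rho,\qquad H_j=[t_j-2\rho,\,t_{j+1}+2\rho],\qquad
N_j=\lceil N\theta_1\cdots\theta_j\rceil .
\]
From now on $t\geq t_0$. Note that $t_0<0$ and that each $t$ lies in one or two of the $H_j$.
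Since $\theta_1\cdots\theta_P=e^{\pi\gamma}$ one has
\begin{equation}\label{growth}
N_j\asymp Ne^{\gamma t/2}\ \mbox{ for all } t\in H_j,
\qquad N_{j+P}\geq e^{\pi\gamma/2}N_j .
\end{equation}
So the $N_j$ grow geometrically, and a condition of the form $N_j\asymp B$ is satisfied
by at most $C$ indices $j$.

Let $\zeta_j\in\Ni^2$ be the point with $j$-coordinates $(N_j,1)$ and set
$\Lambda_j(t)=Q(t,\zeta_j)$.
Then $\Lambda_{j-1}-\Lambda_j=A_j\,(r_jN_{j-1}^2-N_j^2+1-r_j)$.
By the choice of $\rho$ it follows that
\begin{equation}\label{gap}
\Lambda_{j-1}(t)-\Lambda_j(t)\geq cN_j^2
\quad\mbox{if } j\geq1 \mbox{ and } |t-t_j|\leq2\rho .
\end{equation}
Define $E_j>0$ by $E_j'=-\Lambda_jE_j$, together with $E_0(t_0)=1$ and
$E_j(t_j)=E_{j-1}(t_j)$. Set $E(t)=\max\{E_j(t):t\in H_j\}$.
By \eqref{gap} one has $E=E_j$ on $[t_j,t_{j+1}]$. Hence \eqref{growth} gives
\begin{equation}\label{decay}
-\log E(t)\asymp N^2e^{\gamma t}\quad\mbox{for all } t\geq0 .
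\end{equation}

Next we define the weight. For all $\xi\in\Ni^2$ set
\[
W_j(t,\xi)=E_j(t)\,e^{-\sigma|\xi-\zeta_j|},\qquad
W(t,\xi)=\max\{W_j(t,\xi):t\in H_j\}.
\]
Then
\begin{equation}\label{lip}
W(t,\xi)\leq E(t),\qquad W(t,\xi')\leq e^{\sigma|\xi-\xi'|}\,W(t,\xi).
\end{equation}

\begin{lemma}\label{weight}
Let $\xi\in\Ni^2$. There are $s_j=s_j(\xi)$ with $s_0=t_0$ and $|s_j-t_j|\leq\rho/2$
such that $W=W_j$ on the closure of $I_j=I_j(\xi)=[s_j,s_{j+1})$. Moreover,
\begin{equation}\label{ratio}
W_j(t,\xi)\leq e^{-cN_j^2\dist(t,I_j)}\,W(t,\xi)\quad\mbox{for all } t\in H_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $j\geq1$. On $H_{j-1}\cap H_j$ the function $\log(W_j/W_{j-1})$ has derivative at
least $cN_j^2$ by~\eqref{gap}.
At $t_j$ its modulus is at most $\sigma|\zeta_j-\zeta_{j-1}|\leq C\sigma N_j$.
So it has a unique zero $s_j$ in $H_{j-1}\cap H_j$, and $|s_j-t_j|\leq C\sigma/N_j\leq\rho/2$.
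Both statements follow.
\end{proof}

Let $X$ be the Banach space of all $f=\sum_{\xi\in\Ni^2}f_\xi(t)S_\xi$ with real measurable
coefficients on $[t_0,\infty)$ such that
\[
\|f\|_X=\sum_{\xi\in\Ni^2}\|f_\xi/W(\cdot,\xi)\|_\infty<\infty .
\]
Choose smooth functions $\chi_j\colon\Ri\to[0,1]$, supported in $H_j$, such that
$|\chi_j'|\leq C$ and $\chi_j=1$ on $[t_j-\rho,t_{j+1}+\rho]$.
The approximate solution is
\[
u^0=\sum_{j\geq0}u_j,\qquad u_j=\chi_jE_jS_{\zeta_j}.
\]
One has $\cl u^0=\sum_j\chi_j'E_jS_{\zeta_j}$ and $E_j=W_j(\cdot,\zeta_j)$.
The support of $\chi_j'$ has distance at least $\rho/2$ to $I_j(\zeta_j)$.
Therefore \eqref{ratio} implies that
\begin{equation}\label{error}
\|\cl u^0\|_X\leq C\sum_{j\geq0}e^{-cN_j^2}\leq Ce^{-cN^2}.
\end{equation}

\section{Crossings}\label{Scross}

In this section we solve the equation $\cl w=f$ in $X$, subject to countably many
conditions on $f$.
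Fix $\xi\in\Ni^2$ and write $w_\xi=Wv$ and $f_\xi=Wg$.
Since $W(\cdot,\xi)$ is continuous and piecewise smooth, the equation for $w_\xi$ becomes
\begin{equation}\label{ode}
v'+mv=g ,
\end{equation}
where, in $j$-coordinates,
\begin{equation}\label{m}
m(t)=Q(t,\xi)-\Lambda_j(t)=A_j(t)\,\big(k^2-N_j^2+r_j(t)\,(l^2-1)\big)
\quad\mbox{for all } t\in I_j .
\end{equation}
The function $m$ is right continuous.

By analyticity there is an integer $\nu\geq2$ such that
$\sum_{i=1}^{\nu-1}|r_j^{(i)}|\geq c$ on $\Ri$. Then
\begin{equation}\label{sublevel}
\int_J|r_j-b|\geq c\,|J|^\nu
\end{equation}
for all $b\in\Ri$ and all intervals $J\subset H_j$.
Indeed, the Taylor polynomial of $r_j-b$ of degree $\nu-1$ at an end point of $J$ has
norm at least $c|J|^\nu$ in $L_1(J)$, by scaling and equivalence of norms.
The remainder has norm at most $C|J|^{\nu+1}$.
This proves \eqref{sublevel} for short intervals, and the general case follows by
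passing to a subinterval.

\begin{lemma}\label{signs}
Let $\xi\in\Ni^2$.
\begin{enumerate}
\item $m(s_j)-m(s_j-)\geq cN_j^2$ for all $j\geq1$.
\item One has $|m|\geq1$ on $I_j$ for all but at most $C$ indices $j$.
Moreover, $m(t)<0$ for all large $t$.
\item If $k\neq N_j$ then $\int_J|m|\geq cN_j|J|^\nu$ for every interval $J\subset I_j$.
\item Let $t\in I_j$ be the right end point of a component of $\{m>0\}$.
Then $t>\tau_j$. Moreover, $m>0$ on $[\tau_j,t)$ and $m<0$ on $(t,s_{j+1})$. Finally,
\begin{equation}\label{cross}
k<N_j,\qquad l\geq2,\qquad (N_j-k)(N_j+k)=r_j(t)\,(l^2-1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Statement I follows from \eqref{gap}.
Since $Q\asymp|\xi|^2$ and $\Lambda_j\asymp N_j^2$, one has $|m|\geq cN_j^2$ on $I_j$
unless $N_j\asymp|\xi|$, and $m<0$ on $I_j$ for all large $j$. This gives II.

In III one has $|k^2-N_j^2|\geq N_j$.
If $(l^2-1)\max r_j\leq N_j/2$ then $|m|\geq cN_j$ on $I_j$.
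Otherwise $l^2-1\geq cN_j$ and we apply \eqref{sublevel} to \eqref{m}.

In IV the function $m$ is positive immediately to the left of $t$, and $m(t)\leq0$.
By I the point $t$ lies in the interior of $I_j$, so $m(t)=0$.
If $l=1$ then the sign of $m$ is constant on $I_j$. Hence $l\geq2$, and \eqref{cross} follows.
On $I_j$ the sign of $m$ is that of $r_j-r_j(t)$.
Since $I_j\subset(\tau_{j-1},\tau_{j+1})$, the monotonicity properties of $r_j$ give the
remaining claims.
\end{proof}

In the situation of Lemma~\ref{signs}.IV we call $\kappa=(\xi,j)$ a {\bf crossing} and write
$t_\kappa=t$. The time $t_\kappa$ is determined by $\kappa$.
It is the moment at which the mode $\xi$ starts to decay more slowly than the mode $\zeta_j$.
Let $\cc$ be the set of all crossings.
For each $\xi$ there are at most $C$ crossings, by Lemma~\ref{signs}.II.
For each $j$ there are at most $CN_j^2$ crossings, by~\eqref{cross}.

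As in the Lyapunov--Perron method, we integrate \eqref{ode} forwards where $m>0$ and
backwards elsewhere. Set $K(t,s)=\exp(-|\int_s^t|m|\,|)$. Lemma~\ref{signs}.II implies that
\begin{equation}\label{K}
K(t,s)\leq\min\{1,\,Ce^{-|t-s|}\}.
\end{equation}
Let $g$ be bounded. Define
\[
v(t)=\int_\alpha^tK(t,s)\,g(s)\,ds
\qquad\mbox{or}\qquad
v(t)=-\int_t^\beta K(t,s)\,g(s)\,ds ,
\]
according as $t$ lies in a component of $\{m>0\}$ with left end point $\alpha$, or in a
component of $\{m\leq0\}$ with right end point $\beta\leq\infty$.
There are finitely many components, and $v$ solves \eqref{ode} on each of them.
At the left end point of a component of $\{m>0\}$ the function $v$ is continuous, with value $0$.
At a crossing $\kappa$ one has
\[
v(t_\kappa-)-v(t_\kappa+)=\int_{J_\kappa}K(t_\kappa,s)\,g(s)\,ds ,
\]
where $J_\kappa$ is the union of the two components which meet at $t_\kappa$.
Let $\mu_\kappa$ be the probability measure on $J_\kappa$ with density proportional to
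$K(t_\kappa,\cdot)$. Set
\[
(Rf)_\xi=Wv,\qquad (Mf)_\kappa=\int g\,d\mu_\kappa .
\]
These definitions make sense as soon as each $f_\xi/W(\cdot,\xi)$ is bounded.
We have proved the following.

\begin{prop}\label{solve}
The maps $R\colon X\to X$ and $M\colon X\to\ell_1(\cc)$ have norm at most~$C$.
If each $f_\xi/W(\cdot,\xi)$ is bounded and $Mf=0$, then the coefficients of $w=Rf$ are locally
Lipschitz continuous and satisfy $w_\xi'+Q(\cdot,\xi)\,w_\xi=f_\xi$ almost everywhere.
\end{prop}

The measure $\mu_\kappa$ is almost a point mass. Set $\delta_j=N_j^{-1/(2\nu)}$.

\begin{lemma}\label{conc}
Let $\kappa=(\xi,j)\in\cc$ and
$J_\kappa^0=J_\kappa\cap[t_\kappa-\delta_j,t_\kappa+\delta_j]$.
Then $J_\kappa^0\subset I_j$, the density of $\mu_\kappa$ is at most $CN_j$, and
$\mu_\kappa(J_\kappa\setminus J_\kappa^0)\leq Ce^{-c\sqrt{N_j}}$.
\end{lemma}

\begin{proof}
By \eqref{cross} one has $l\leq CN_j$. So $|m(t)|\leq CN_j^2|t-t_\kappa|$ on $I_j$.
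The interval $[\tau_j,s_{j+1})$ contains $t_\kappa$, has length at least $\rho$ and is contained in
$J_\kappa\cap I_j$.
On it $K(t_\kappa,s)\geq\exp(-CN_j^2(s-t_\kappa)^2)$.
Hence $\int_{J_\kappa}K(t_\kappa,\cdot)\geq c/N_j$, which gives the bound on the density.

Next, $t_\kappa-\delta_j>\tau_j-\rho>s_j$.
If $s_{j+1}\leq t_\kappa+\delta_j$ then $m(s_{j+1})\geq cN_j^2-CN_j^2\delta_j>0$ by
Lemma~\ref{signs}.I, so that $J_\kappa$ ends at $s_{j+1}$.
Thus $J_\kappa^0\subset I_j$ in all cases.

Finally let $s\in J_\kappa\setminus J_\kappa^0$.
Between $t_\kappa$ and $s$ lies a subinterval of $J_\kappa^0$ of length $\delta_j$.
So $K(t_\kappa,s)\leq e^{-c\sqrt{N_j}}$ by Lemma~\ref{signs}.III.
Take the geometric mean of this bound and \eqref{K}, integrate over $s$ and multiply by $CN_j$.
\end{proof}

\section{The potential}\label{Spot}

We now show that the conditions of Proposition~\ref{solve} can be met by a suitable choice
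of the potential. We use potentials of the form
\begin{equation}\label{q}
q(t,x)=4\sum_{\eta\in\Ni^2}q_\eta(t)\cos(\eta_1x_1)\cos(\eta_2x_2),
\end{equation}
and we set $q_\eta=0$ if $\eta_1\eta_2=0$. By the addition formulas,
\begin{equation}\label{prod}
(qS_\zeta)_\xi=q_{(d_1,d_2)}-q_{(p_1,d_2)}-q_{(d_1,p_2)}+q_{(p_1,p_2)},
\quad\mbox{where } d_i=|\xi_i-\zeta_i|,\ p_i=\xi_i+\zeta_i,
\end{equation}
for all $\xi,\zeta\in\Ni^2$.
The first index in \eqref{prod} has length $|\xi-\zeta|$ and the other three have length at least
$|\xi-\zeta|+2$.
For fixed $\zeta$ each $\eta\in\Ni^2$ occurs for at most four values of~$\xi$.

Let $\kappa=(\xi,j)\in\cc$ and $\zeta=\zeta_j$.
Then the four indices have $j$-coordinates $(N_j\pm k,\,l\pm1)$.
We call them the {\bf frequencies} of $\kappa$.
The one with $j$-coordinates $(N_j-k,\,l-1)$ is denoted by $\eta(\kappa)$.
It belongs to $\Ni^2$ by \eqref{cross}.
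The next lemma is the key to the construction.

\begin{lemma}\label{sep}
There is a $D\in\Ni$, depending only on $a_1$, $a_2$ and $\gamma$, such that each
$\eta\in\Ni^2$ is a frequency of at most $D$ crossings.
Moreover, if $\kappa\neq\kappa'$ and $\eta(\kappa)=\eta(\kappa')$ then
$\dist(t_\kappa-t_{\kappa'},2\pi\Zi)\geq c$.
\end{lemma}

\begin{proof}
Suppose that $\eta$ is a frequency of $(\xi,j)$ and has $j$-coordinates $(y,z)$.
If $y=N_j+k$ then $N_j\asymp y$.
If $y=N_j-k$ then $N_j\asymp z^2/y$ by \eqref{cross}.
So there are at most $C$ possibilities for $j$, and for each $j$ at most four for $\xi$.

Next let $\kappa=(\xi,j)$ and $\kappa'=(\xi',j')$ be different, with $\eta(\kappa)=\eta(\kappa')$.
Then $j\neq j'$, say $j<j'$.
One has $t_\kappa\in(\tau_j,\tau_{j+1}-3\rho)$ and $t_{\kappa'}\in(\tau_{j'},\tau_{j'+1}-3\rho)$.
If $j'-j\notin P\Zi$ then these intervals have distance at least $3\rho$ modulo $2\pi$.
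If $j'-j\in P\Zi$ then $r_{j'}=r_j$, and $\eta(\kappa)$ has the same coordinates $(y,z)$ for
$j$ and $j'$. So \eqref{cross} and \eqref{growth} give
\[
\frac{r_j(t_{\kappa'})}{r_j(t_\kappa)}=\frac{2N_{j'}-y}{2N_j-y}
\geq\frac{N_{j'}}{N_j}\geq e^{\pi\gamma/2}.
\]
The claim follows since $\log r_j$ is Lipschitz continuous and $2\pi$-periodic.
\end{proof}

Let $Y$ be the Banach space of all $q$ as in \eqref{q} such that each $q_\eta$ is a real
trigonometric polynomial of degree at most $D$ and
\[
\|q\|_Y=\sum_{\eta\in\Ni^2}[q]_\eta<\infty,
\qquad\mbox{where } [q]_\eta=e^{\sigma|\eta|}\|q_\eta\|_\infty .
\]
It follows from \eqref{prod} and \eqref{lip} that
\begin{equation}\label{algebra}
\|qf\|_X\leq4\,\|q\|_Y\|f\|_X
\end{equation}
for all $q\in Y$ and $f\in X$.
The function $u^0$ does not belong to $X$, so the product $qu^0$ needs a separate argument.
Set $b_{j,\xi}=e^{\sigma|\xi-\zeta_j|}\|(qS_{\zeta_j})_\xi\|_\infty$. Then
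\begin{equation}\label{b}
\frac{|(qu_j)_\xi|}{W(\cdot,\xi)}\leq b_{j,\xi}\,\chi_j\,\frac{W_j(\cdot,\xi)}{W(\cdot,\xi)}
\leq b_{j,\xi},
\qquad\sum_{\xi}b_{j,\xi}\leq4\|q\|_Y .
\end{equation}
In particular $|(qu^0)_\xi|\leq8\|q\|_Y\,W(\cdot,\xi)$. Hence $R(qu^0)$ and $M(qu^0)$ are defined.

\begin{lemma}\label{Rq}
If $q\in Y$ then $R(qu^0)\in X$ and $\|R(qu^0)\|_X\leq C\|q\|_Y$.
\end{lemma}

\begin{proof}
Let $j\geq0$ and let $\xi$ have $j$-coordinates $(k,l)$. First suppose that $k\neq N_j$.
By Lemma~\ref{signs}.III one has $\int_{I_j}K(t,s)\,ds\leq CN_j^{-1/\nu}$ for all
$t\in\overline{I_j}$.
The same bound holds for all other $t$, since $K(t,s)$ decreases when $t$ moves away from $I_j$.
Moreover, $\int_{H_j\setminus I_j}W_j/W\leq CN_j^{-2}$ by \eqref{ratio}. So \eqref{b} gives
\[
\|(R(qu_j))_\xi/W(\cdot,\xi)\|_\infty\leq CN_j^{-1/\nu}\,b_{j,\xi}.
\]
The sum of these terms over $\xi$ and $j$ is at most $C\|q\|_Y$.

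If $k=N_j$ then \eqref{K} gives the bound $Cb_{j,\xi}$ instead.
In this case only indices $\eta$ with first $j$-coordinate $2N_j$ contribute
to~\eqref{prod}.
A given $\eta$ has this property for at most $C$ values of $j$.
So the sum of these terms is also at most $C\|q\|_Y$.
\end{proof}

\begin{prop}\label{inverse}
There is a $\sigma_0\geq1$, depending only on $a_1$, $a_2$ and $\gamma$, such that the following
holds if $\sigma\geq\sigma_0$.
The formula $Tq=M(qu^0)$ defines a bounded operator $T\colon Y\to\ell_1(\cc)$, which has a
linear right inverse $G$ with $\|G\|\leq C$.
\end{prop}

\begin{proof}
Define $T_0\colon Y\to\ell_1(\cc)$ by
$(T_0q)_\kappa=e^{\sigma|\eta(\kappa)|}\,q_{\eta(\kappa)}(t_\kappa)$.
Then $\|T_0\|\leq D$. For all $\kappa\in\cc$ set
\[
p_\kappa(t)=\prod_{\kappa'}\frac{1-\cos(t-t_{\kappa'})}{1-\cos(t_\kappa-t_{\kappa'})},
\]
where the product is over all $\kappa'\neq\kappa$ with $\eta(\kappa')=\eta(\kappa)$.
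By Lemma~\ref{sep} this is a trigonometric polynomial of degree at most $D$ with
$\|p_\kappa\|_\infty\leq C$. Hence
\[
(G_0\lambda)_\eta=e^{-\sigma|\eta|}\sum_{\kappa\,:\,\eta(\kappa)=\eta}\lambda_\kappa\,p_\kappa
\]
defines an operator $G_0\colon\ell_1(\cc)\to Y$ with $T_0G_0=I$ and $\|G_0\|\leq C$.
We claim that
\begin{equation}\label{close}
\|T-T_0\|\leq C\,(e^{-2\sigma}+N^{-1/(2\nu)}).
\end{equation}
Granted this, $\|TG_0-I\|\leq1/2$ if $\sigma_0$ and $N$ are large, and we take
$G=G_0(TG_0)^{-1}$.

Let $\kappa=(\xi,j)\in\cc$. Then
\[
(Tq-T_0q)_\kappa=\int\Big(\frac{(qu^0)_\xi}{W(\cdot,\xi)}-(T_0q)_\kappa\Big)\,d\mu_\kappa .
\]
The integrand is bounded by $9\|q\|_Y$.
By Lemma~\ref{conc} the set $J_\kappa\setminus J_\kappa^0$ contributes at most
$Ce^{-c\sqrt{N_j}}\|q\|_Y$.
There are at most $CN_j^2$ crossings with index $j$, so the sum of these contributions
over $\cc$ is at most $CN^{-1}\|q\|_Y$.

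Since $J_\kappa^0\subset(\tau_j-\rho,s_{j+1})$, one has $u^0=u_j+u_{j+1}$ on $J_\kappa^0$.
By \eqref{b}, \eqref{ratio} and the bound on the density, the term $u_{j+1}$ contributes
at most $CN_j\,N_j^{-2}\,b_{j+1,\xi}$.
Again the sum over $\cc$ is at most $CN^{-1}\|q\|_Y$.

Finally, on $J_\kappa^0\subset I_j$ one has $\chi_j=1$ and $W=W_j$. Therefore
\[
\frac{(qu_j)_\xi}{W(\cdot,\xi)}=e^{\sigma|\eta(\kappa)|}\,(qS_{\zeta_j})_\xi
\]
on this set. Insert \eqref{prod}.
Each of the three frequencies $\eta\neq\eta(\kappa)$ of $\kappa$ contributes at most
$e^{-2\sigma}[q]_\eta$.
For the remaining frequency, Bernstein's inequality gives
\[
\big|e^{\sigma|\eta(\kappa)|}q_{\eta(\kappa)}(s)-(T_0q)_\kappa\big|
\leq D\,\delta_j\,[q]_{\eta(\kappa)}
\]
for all $s\in J_\kappa^0$.
Summing over $\cc$ and using Lemma~\ref{sep} one obtains \eqref{close}.
\end{proof}

A contraction argument completes the construction.

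\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\sigma\geq\sigma_0$. For all $h\in X$ set
\[
q(h)=-GMh,\qquad w(h)=R\big(q(h)\,u^0+h\big).
\]
These are linear maps from $X$ into $Y$ and $X$, with norm at most $C$, by
Propositions~\ref{solve} and~\ref{inverse} and Lemma~\ref{Rq}.
Define $\Phi\colon X\to X$ by
\[
\Phi(h)=q(h)\,w(h)-\cl u^0 .
\]
By \eqref{algebra} one has
$\|\Phi(h)-\Phi(h')\|_X\leq C(\|h\|_X+\|h'\|_X)\,\|h-h'\|_X$.
In view of \eqref{error}, the map $\Phi$ is a strict contraction of the closed ball with centre $0$
and radius $2\|\cl u^0\|_X$ into itself.
Let $h$ be its fixed point and write $q=q(h)$, $w=w(h)$ and $u=u^0+w$. Then
\begin{equation}\label{small}
\|q\|_Y+\|w\|_X\leq Ce^{-cN^2}.
\end{equation}
The series \eqref{q} converges uniformly for $t\in\Ri$ and $|{\rm Im}\,x_i|\leq\sigma$, and its sum is
bounded by $4\|q\|_Y$. So Statement I holds if $N$ is large.

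One has $M(qu^0+h)=Tq+Mh=0$. Hence Proposition~\ref{solve} gives
\[
\cl w=qu^0+h=qu^0+qw-\cl u^0
\]
coefficientwise, that is, $\cl u=qu$.
On a bounded time interval $e^{\sigma|\xi|}W(t,\xi)$ is bounded uniformly in $t$ and $\xi$.
So the series for $u$ converges locally uniformly, and $u$ is a continuous distributional
solution of $\cl u=qu$ on $(t_0,\infty)\times\Ri^2$.
By interior parabolic regularity it is smooth there.
It vanishes on $\partial\Omega$ because each $S_\xi$ does.

Let $t\in[t_j,t_{j+1}]$.
Then $(u^0)_{\zeta_j}(t)=E(t)$ and $\sum_\xi|(u^0)_\xi(t)|\leq2E(t)$.
Moreover, $\sum_\xi|w_\xi(t)|\leq\|w\|_X\,E(t)\leq E(t)/2$ by \eqref{lip} and \eqref{small}.
Therefore $\|u(t)\|_2\asymp E(t)$, and Statement II follows from \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{main} to the coefficients $a_1(-t)$ and $a_2(-t)$.
This gives a potential $\tilde q$ and a solution $\tilde u$.
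Set $q(t,x)=\tilde q(-t,x_1,x_2)$ and
\[
v(t,x)=\tilde u(t,x_1,x_2)\prod_{i=3}^n e^{-\int_0^ta_i(-s)\,ds}\sin x_i .
\]
Let $U$ be the period map of \eqref{eq}.
The equation with the coefficients $a_i(-t)$ and the potential $\tilde q$ has period map $U^*$,
and $v$ is a solution of it.
So the vectors $v_k=v(2\pi k)$ satisfy $U^*v_k=v_{k+1}$.
They are non-zero and $\lim_{k\to\infty}\|v_k\|_2^{1/k}=0$.

Let $\varphi$ be a generalized eigenvector of $U$ for a non-zero eigenvalue.
It lies in a finite dimensional invariant subspace $F$ on which $U$ is invertible.
For all $i,k\geq0$ one has
\[
|(\varphi,v_i)|=|((U|_F)^{-k}\varphi,\,v_{i+k})|
\leq\|(U|_F)^{-1}\|^k\,\|\varphi\|_2\,\|v_{i+k}\|_2 .
\]
The right hand side tends to $0$ as $k\to\infty$.
Hence $\varphi$ is orthogonal to the span $V$ of the~$v_i$.
Suppose that $V$ is finite dimensional.
Then $U^*|_V$ has spectral radius $0$, so it is nilpotent.
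This is impossible since $v_k\neq0$ for all $k$.
\end{proof}

\section{The optimal rate}\label{Sopt}

We finish with the lower bounds announced in the introduction.
The proof is the classical argument with the Dirichlet quotient, see \cite{AN}.

\begin{prop}\label{sharp}
Let $n=2$ and let $u\in C^\infty([0,\infty)\times\overline\Omega)$ be a real solution
of~\eqref{eq} with $u(0)\neq0$.
Then there exists a $B>0$ such that the following holds for all $t\geq0$.
\begin{enumerate}
\item If $a_2/a_1$ is not constant then $\|u(t)\|_2\geq\exp(-Be^{\gamma_0t})$.
\item If $a_2/a_1$ is constant then $\|u(t)\|_2\geq\exp(-B(1+t^2))$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $A(t)=-a_1\partial_1^2-a_2\partial_2^2$ and
\[
b=\max\{a_1'/a_1,\,a_2'/a_2\}=(\log a_1)'+\big((\log(a_2/a_1))'\big)^+ .
\]
Then $b$ is periodic with mean $\gamma_0$.
Let $[0,t_*)$ be the maximal interval on which $u(t)\neq0$.
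On it define $\lambda=(Au,u)/\|u\|_2^2$. Since $((A-\lambda)u,u)=0$ one has
\begin{align*}
\lambda'\,\|u\|_2^2
&=(A'u,u)-2\,\|(A-\lambda)u\|_2^2+2\,((A-\lambda)u,\,qu)\\
&\leq\big(b\,\lambda+\tfrac12\|q\|_\infty^2\big)\,\|u\|_2^2 .
\end{align*}
By Gronwall's lemma there is a $B_1>0$ such that $\lambda(t)\leq B_1e^{\gamma_0t}$ if $\gamma_0>0$,
and $\lambda(t)\leq B_1(1+t)$ if $\gamma_0=0$.
Moreover, $(\log\|u\|_2)'\geq-\lambda-\|q\|_\infty$.
Integration gives the stated bounds on $[0,t_*)$, and these imply that $t_*=\infty$.
\end{proof}

\begin{thebibliography}{Kuc2}

\bibitem[AN]{AN} S. Agmon and L. Nirenberg,
Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space.
{\em Comm. Pure Appl. Math.} {\bf 20} (1967), 207--229.

\bibitem[CLM]{CLM} S.-N. Chow, K. Lu and J. Mallet-Paret,
Floquet theory for parabolic differential equations.
{\em J. Differential Equations} {\bf 109} (1994), 147--200.

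\bibitem[EZK]{EZK} A. Eden, S. Zelik and V. Kalantarov,
Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors.
{\em Russian Math. Surveys} {\bf 68} (2013), 199--226.

\bibitem[KZ]{KZ} A. Kostianko and S. Zelik,
Inertial manifolds for 1D reaction-diffusion-advection systems.
Part II: periodic boundary conditions. arXiv:1702.08559.

\bibitem[KLP]{KLP} S. Krymskii, A. Logunov and F. Pagano,
Eigenfunctions with double exponential rate of localization. arXiv:2501.15354.

\bibitem[Kuc1]{Kuc1} P. Kuchment,
{\em Floquet theory for partial differential equations}.
Birkh\"auser, Basel, 1993.

\bibitem[Kuc2]{Kuc2} P. Kuchment,
An overview of periodic elliptic operators.
{\em Bull. Amer. Math. Soc.} {\bf 53} (2016), 343--414.

\bibitem[KX]{KX} I. Kukavica and Q. Xu,
Quantitative decay for linear parabolic equations. arXiv:2609.30630.

\bibitem[Mes]{Mes} V.Z. Meshkov,
On the possible rate of decay at infinity of solutions of second order partial differential equations.
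{\em Math. USSR Sbornik} {\bf 72} (1992), 343--361.

\bibitem[Mil]{Mil} K. Miller,
Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint
divergence form with H\"older continuous coefficients.
{\em Arch. Rational Mech. Anal.} {\bf 54} (1974), 105--117.

\bibitem[Pli]{Pli} A. Pli\'s,
On non-uniqueness in Cauchy problem for an elliptic second order differential equation.
{\em Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} {\bf 11} (1963), 95--100.

\bibitem[Yud]{Yud} V.I. Yudovich,
{\em The linearization method in hydrodynamical stability theory}.
Amer. Math. Soc., Providence, 1989.

\end{thebibliography}

\end{document}
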